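\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[round]{natbib}

\def\T{{\mathrm{\scriptscriptstyle T}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Optimal sample sizes for determining the number of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A factor model with enough components represents any covariance matrix, so choosing the number of factors means deciding where a factorization can be truncated. Existing guarantees for this decision assume that the factors are few or strong. We find the number of observations it requires, up to universal constants, with no assumption on the loadings or on the unknown error variances. For $p$ Gaussian variables and $k\le p/4$, distinguishing a $k$-factor model from a distribution at Kullback--Leibler discrepancy $\varepsilon^2$ from all such models takes $p+pk/\{\varepsilon^2\log^4(ek)\}$ observations. The answer is the same when the alternative is equally far from every model with $p/4$ factors. If a small fraction $\gamma^2$ of that discrepancy is tolerated under the null hypothesis, two of the four logarithms become $\log\min(ek,1/\gamma)$. The lower bound constrains the posterior under every infinite factorization prior. The upper bound yields an optimal rule for selecting $k$, and confidence bounds on the truncation error that can be evaluated at any posterior draw. The classical likelihood ratio test is shown to be suboptimal.
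\end{abstract}

{\small Close fit; Factor analysis; Goodness of fit; Infinite factorization; Minimax testing; Truncation error; Weak factors.}

\section{Introduction}

Factor models describe the dependence among $p$ variables through a covariance matrix $\Omega=\Lambda\Lambda^\T+\Sigma$, where $\Lambda$ has $k$ columns and $\Sigma$ is diagonal. Every covariance matrix has this form for large $k$, so the content of the model is that $k$ is small. Infinite factorization priors leave $k$ unbounded and shrink the later columns of $\Lambda$ \citep{BD11,LDD20}. \citet{SCD22} give a general class of such priors. They bound the truncation error under the prior and examine its posterior by simulation. Behind these constructions lies a basic question: how much data is needed to establish that $k$ factors are enough?

The classical tools are the likelihood ratio test of exact fit \citep{La40,Ba50} and the test of close fit \citep{BC92}. The chi-squared calibration of the likelihood ratio fails at singular points of the model \citep{Dr09} and in high dimensions \citep{HWX21}. Consistent selection of $k$ is possible through information criteria \citep{BN02}, eigenvalue thresholding \citep{CMW15} and suitable priors \citep{OLK23}, provided the weakest factor stands above the noise. At the other extreme, testing $\Omega=I$ against alternatives at Frobenius distance $\varepsilon$ takes of order $p/\varepsilon^2$ observations \citep{CM13}, and the power attainable against one weak factor is known \citep{OMH13}.

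This literature leaves two difficulties. The first is that a factorization with decreasing weights need not have a weakest factor above the noise. Many factors can be individually invisible and jointly important. The natural benchmarks for the sample size are then $p/\varepsilon^2$, as for a simple null hypothesis, and $pk/\varepsilon^2$, as for estimating all the loadings. They differ by a factor $k$, and we know of no result that decides between them. \citet{Fa26} bases confidence statements on the distance to the $k$-factor class, notes that they can be very conservative, and leaves sharp boundaries for composite hypotheses open.

The second difficulty is that the null hypothesis is large and only approximately true. The $p$ error variances are unknown, may be close to zero and need not be identifiable. Users of an infinite factorization also expect the discarded factors to be small but not absent, so a useful test must tolerate some lack of fit.

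We determine the sample size with both difficulties present, for all separations and with the exact dependence on the tolerance. The proofs use moment matching and its dual, polynomial approximation. These methods are due to \citet{LNS99} and were applied to support size and sparsity by \citet{WY19} and \citet{CV19}. Their use for eigenvalues follows \citet{KV17} and especially \citet{TV21}, who estimate Schatten norms of a matrix observed in white noise of known variance. The closest testing results concern the rank of a quantum state in trace distance, where \citet{FOW26} and \citet{Wa26} obtain nearly tight lower bounds from moment matching with Haar eigenvectors. Our lower bound uses the same device. Tolerance has been studied for discrete distributions by \citet{CJKL21} and for sequence models by \citet{KMWB25}. The new ingredients here are a spectral approximation that is uniform over all error variances, and matching analytic constructions that identify the price of tolerance.

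\section{Goodness of fit of truncated factor models}

\subsection{Model specification}

Let $y_1,\ldots,y_n$ be independent $N_p(0,\Omega)$ vectors, with $p\ge4$ and $\Omega$ an arbitrary positive definite matrix, and let $S=n^{-1}\sum_i y_iy_i^\T$. Let $\cD$ be the set of positive definite diagonal matrices and
\[
\cF_k=\{\Lambda\Lambda^\T+\Sigma:\ \Lambda\in\R^{p\times k},\ \Sigma\in\cD\}.
\]
We measure the error of the best truncation at $k$ factors by
\[
\Delta_k(\Omega)^2=\inf_{\Omega'\in\cF_k}K(\Omega,\Omega'),\qquad
K(\Omega,\Omega')=\tr(\Omega'^{-1}\Omega)-\log\det(\Omega'^{-1}\Omega)-p .
\]
The function $K$ is twice the Kullback--Leibler divergence. Thus $\Delta_k^2$ is the population discrepancy that underlies the root mean square error of approximation \citep{BC92}, and $n\Delta_k(S)^2$ is the likelihood ratio statistic. Neither depends on the units of the variables.

\begin{definition}
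For integers $1\le k\le H$, a separation $\varepsilon>0$ and a tolerance $0\le\gamma<1$, the minimax risk is
\[
\mathcal R_n=\inf_\psi\Big\{\sup_{\Delta_k(\Omega)\le\gamma\varepsilon}E_\Omega(\psi)
+\sup_{\Delta_H(\Omega)\ge\varepsilon}E_\Omega(1-\psi)\Big\},
\]
where the infimum is over all tests based on $y_1,\ldots,y_n$.
\end{definition}

The case $\gamma=0$ is the test of exact fit and $\gamma>0$ is the test of close fit. Taking $H$ much larger than $k$ asks only for a rough idea of the number of factors.

Throughout, $c$ and $C$ are positive universal constants. They may change from line to line unless they carry a subscript. The symbols $\lesssim$ and $\asymp$ hide such constants, and $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms.

\subsection{Optimal sample size}

With the convention $1/0=\infty$, put
\[
n_*=p+\frac{pk}{\varepsilon^2\,\log^2(ek)\,\log^2\{\min(ek,1/\gamma)\}} .
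\]

\begin{theorem}\label{th:main}
There are universal constants $c,C,\gamma_0>0$ such that, for all $1\le k\le H\le p/4$, $\varepsilon>0$ and $0\le\gamma\le\gamma_0$,
\begin{itemize}
\item[i.] if $n\ge Cn_*$, then $\mathcal R_n\le0.02$;
\item[ii.] if $n\le cn_*$, then $\mathcal R_n\ge0.8$.
\end{itemize}
\end{theorem}

All proofs are in the Appendix. For $\varepsilon\le1$, exact fit requires of order $pk/\{\varepsilon^2\log^4(ek)\}$ observations, and close fit with a fixed tolerance requires of order $pk/\{\varepsilon^2\log^2(ek)\}$. So for large $k$ a factor model can be validated with a vanishing fraction of the $pk/\varepsilon^2$ observations suggested by its number of parameters, but the saving is only logarithmic.

The sample size does not depend on $H$. Showing that $p/4$ factors are not enough is as hard as showing that $k$ are not. The proof of part ii compares its null matrices only with models having $\Sigma=I$, so knowing the error variances would not change the order of $n_*$ either. The term $p$ is due to nearly singular alternatives. When the second term dominates, it is attained by matrices with all eigenvalues in $[3/4,5/4]$.

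Any decision based on a posterior distribution is a test, which gives the following consequence.

\begin{corollary}\label{co:post}
Let $k\le p/4$, $\gamma=0$ and $n\le cn_*$. Take any prior, possibly depending on $n$, $p$, $k$ and on covariates describing the variables. Let $\mathcal B$ be the event that the posterior gives probability more than $1/2$ to at most $k$ active factors. If $\pr_\Omega(\mathcal B)\ge0.9$ for every $\Omega\in\cF_k$, then $\pr_\Omega(\mathcal B)\ge2/3$ for some $\Omega$ with $\Delta_{\lfloor p/4\rfloor}(\Omega)\ge\varepsilon$.
\end{corollary}

Part ii and Corollary~\ref{co:post} remain true when only fixed transformations of the Gaussian vectors are observed. They therefore apply to the latent covariance matrix in the probit and copula models considered by \citet{SCD22}.

\section{A debiased spectral discrepancy}

\subsection{Uniform estimation of spectral sums}

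In this section $n\ge10^6p$ and $\tau=(p/n)^{1/2}$. For $\Sigma\in\cD$, write the eigenvalues of $\Sigma^{-1}\Omega$ as $e^{\tau t_1}\ge\cdots\ge e^{\tau t_p}$, and those of $\Sigma^{-1}S$ as $e^{\tau\hat t_1}\ge\cdots\ge e^{\tau\hat t_p}$. On this scale the sampling noise is of order one. The classical minimization over the loadings \citep{Jo67} gives
\begin{equation}\label{eq:D}
D_k(\Sigma):=\min_{\Lambda\in\R^{p\times k}}K(\Omega,\Lambda\Lambda^\T+\Sigma)=\sum_{h\in J}g(\tau t_h),\qquad
J=\{h: h>k\text{ or }t_h<0\},
\end{equation}
with $g(x)=e^x-1-x$. Hence $\Delta_k(\Omega)^2=\inf_\Sigma D_k(\Sigma)$.

Call a function $\varphi$ admissible if it is holomorphic near the strip $|\im\zeta|\le101$, is real on $\R$, and for some constant $\varphi_\infty$ satisfies
\[
\|\varphi\|_*:=\sup_{|\im\zeta|\le101}(1+|\zeta|^2)\,|\varphi(\zeta)-\varphi_\infty|<\infty .
\]
We estimate $\sum_h\varphi(t_h)$ by inverting the Marchenko--Pastur equation along a contour, as in \citet{Me08}. Let
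\[
r(\zeta)=\frac{\tau}{1-e^{\tau\zeta}},\qquad
\hat a(\zeta)=\sum_{h=1}^p r(\zeta-\hat t_h),\qquad
w(\zeta)=\zeta-\frac1\tau\log\Big\{1-\frac{\tau\hat a(\zeta)}p\Big\},
\]
\[
\hat F(\varphi)=p\varphi_\infty+\frac1\pi\im\int_{\R+100\mathrm i}[\varphi\{w(\zeta)\}-\varphi_\infty]\,\hat a(\zeta)\,w'(\zeta)\,\mathrm d\zeta .
\]
The effective number of factors at $\Sigma$ is $N(\Sigma)=1+\sum_h\min(t_h^2,1)$.

\begin{proposition}\label{pr:unif}
For every $\Omega$ there is an event of probability at least $0.99$ on which, for all $\Sigma\in\cD$ and all admissible $\varphi$,
\[
\max_h|\hat t_h-t_h|\le8,\qquad
\Big|\hat F(\varphi)-\sum_{h=1}^p\varphi(t_h)\Big|\le C\|\varphi\|_*\,[N(\Sigma)\log\{eN(\Sigma)\}]^{1/2}.
\]
\end{proposition}

The bound does not involve $p$, although it holds over an unbounded $p$-dimensional set of error variances. This is what removes any need to identify or estimate $\Sigma$.

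\subsection{Construction and properties}

The sum in \eqref{eq:D} depends on the ordering of the eigenvalues and is not smooth, so we bracket it using admissible functions. For $1\le\ell\le L$, let
\[
s_0=\frac1{L\ell},\qquad v(t)=(L^2t^2+2L\ell t)^{1/2},\qquad
\kappa(x)\propto\Big(\frac{\sin x}{x}\Big)^6,\quad\int_\R\kappa=1 .
\]
An even entire function of $v(t)$ is entire in $t$, whichever square root is taken. For $s_0\le s\le1$ put $V=v(s)>0$ and $u_s(x)=\int_{x-V/2}^{x+V/2}\kappa$, and define
\begin{align*}
\chi_s(t)&=[u_s(0)-u_s\{v(t)\}]^4,\\
f(t)&=s_0^2\Big\{1-\frac{\sin^2v(t)}{v(t)^2}\Big\}^2
+\frac{t^2}{(t^2+200^2)^2}\Big(\frac12-\int_0^{Lt+\ell}\kappa\Big).
\end{align*}
The function $\chi_s$ counts eigenvalues above level $s$, and $f$ measures small and negative ones.

\begin{lemma}\label{lem:fun}
The functions $f$ and $\chi_s$ are admissible and nonnegative on $\R$, and
\begin{itemize}
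\item[i.] $f(t)\asymp\min(t^2,s_0^2)$ for $t\ge0$, $f(t)\gtrsim t^2$ for $-24\le t\le0$, and $f(t)\lesssim e^{4\ell}\min(t^2,1)$ on $\R$;
\item[ii.] $\chi_s(t)\le1$ for $t\ge0$, $\chi_s(t)\ge1-C(s_0/s)^{5/2}$ for $t\ge s$, and $\chi_s(t)\lesssim e^{24\ell}\min(t^4/s^4,1)$ on $\R$;
\item[iii.] $\|f\|_*$ and $\|\chi_s\|_*$ are at most $e^{C_0L}$.
\end{itemize}
\end{lemma}

Now take $L=L_k=\max\{1,(\log k)/(8C_0)\}$, so that $L_k\asymp\log(ek)$. Let $\hat J$ be the set of $h$ such that either $\hat t_h<-16$, or $h>k$ and $\hat t_h>16$. The debiased discrepancy is
\begin{equation}\label{eq:T}
T_{k,\ell}(\Sigma)=\sum_{h\in\hat J}g(\tau\hat t_h)
+\tau^2\Big[\hat F(f)+\int_{s_0}^1\{\hat F(\chi_s)-k\}_+\,s\,\mathrm ds\Big].
\end{equation}

\begin{theorem}\label{th:sand}
Let $\alpha_{k,\ell}=pk/(nL_k^2\ell^2)$. For every $\Omega$, with probability at least $0.99$,
\[
c_1D_k(\Sigma)-C_1\alpha_{k,\ell}\ \le\ T_{k,\ell}(\Sigma)\ \le\ C_1e^{24\ell}D_k(\Sigma)+C_1\alpha_{k,\ell}
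\]
simultaneously for all $\Sigma\in\cD$, $1\le k\le p$ and $1\le\ell\le L_k$.
\end{theorem}

Let $T_{k,\ell}$ be the infimum of $T_{k,\ell}(\Sigma)$ over $\Sigma\in\cD$ with rational entries. Since $D_k$ is continuous, the same bounds hold for $T_{k,\ell}$ with $\Delta_k(\Omega)^2$ in place of $D_k(\Sigma)$. The test in Theorem~\ref{th:main} rejects when $T_{k,\ell}>c_1\varepsilon^2/2$.

The two tuning parameters explain the form of $n_*$. Proposition~\ref{pr:unif} allows functions whose norm is a small power of $k$, which gives resolution $1/\log k$. The change of variable $v$ refines the resolution just to the right of zero by a further factor $\ell$, at the cost of growth $e^{C\ell}$ to the left of zero. Under exact fit no $t_h$ is negative at the true $\Sigma$, and this growth is harmless. With tolerance $\gamma$ it limits $\ell$ to order $\log(1/\gamma)$.

\subsection{Selecting the number of factors and posterior summaries}

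Let $\hat k$ be the least $k\ge1$ with $T_{k,L_k}\le C_1\alpha_{k,L_k}$, and let $\hat k=p$ if there is none.

\begin{corollary}\label{co:sel}
Let $n\ge10^6p$.
\begin{itemize}
\item[i.] For every $\Omega$, with probability at least $0.99$,
\[
\hat k\le\min\{k\ge1:\Omega\in\cF_k\},\qquad
\Delta_{\hat k}(\Omega)^2\le\frac{Cp\hat k}{n\log^4(e\hat k)} .
\]
\item[ii.] If $k\le p/4$ and a rule $\tilde k$ has $\pr_\Omega(\tilde k\le k)\ge0.9$ throughout $\cF_k$, then $\pr_\Omega(\tilde k\le k)\ge2/3$ for some $\Omega$ with $\Delta_k(\Omega)^2\ge cpk/\{n\log^4(ek)\}$.
\end{itemize}
\end{corollary}

Thus, among rules that do not overestimate the number of factors, $\hat k$ has the best possible guarantee on the truncation error, up to a constant.

Because Theorem~\ref{th:sand} is uniform, $\Sigma$ and $k$ may depend on the data in any way. Suppose a sampler for an infinite factor model returns truncation levels $H^{(j)}\le p$ and error covariances $\Sigma^{(j)}$. With probability at least $0.99$, every draw satisfies
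\[
\Delta_{H^{(j)}}(\Omega)^2\le\{T_{H^{(j)},\ell}(\Sigma^{(j)})+C_1\alpha_{H^{(j)},\ell}\}/c_1\qquad(1\le\ell\le L_{H^{(j)}}).
\]
This is a frequentist bound for the true $\Omega$. It is valid whatever the prior and whether or not the chain has converged. Evaluating it takes one eigendecomposition and numerical integration.

\section{Comparison with the likelihood ratio test}

The classical test gains none of the logarithms in Theorem~\ref{th:main}, however its critical value is fixed. This is so even in its traditional regime, where $p$ is fixed and $n\to\infty$.

\begin{proposition}\label{pr:lrt}
Fix $p$ and $k$ with $C\le k\le cp$. Suppose the tests that reject when $n\Delta_k(S)^2>q_n$, with $q_n$ nonrandom, have level at most $0.1$ on $\cF_k$. Then there are matrices $\Omega_n$, with $\Delta_{\lfloor p/4\rfloor}(\Omega_n)^2\gtrsim pk/n$, along which the upper limit of the power is at most $0.1$.
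\end{proposition}

The likelihood ratio test therefore needs at least of order $pk/\varepsilon^2$ observations as $\varepsilon\to0$. Under a diffuse alternative its $k$ free factors absorb enough noise to hide the lack of fit.

Our comparison concerns sample sizes only. The constants have not been tuned for numerical use. Like maximum likelihood, $T_{k,\ell}$ involves a nonconvex minimization over $\Sigma$, for which we claim no polynomial-time algorithm. The upper bounds are proved for Gaussian observations, and the lower bounds allow dense loadings. Assuming sparsity under both hypotheses gives a different problem, which we do not treat.

\appendix
\section*{Appendix}

\subsection*{Lemmas and proofs for the upper bound}

We use three published results.
\begin{itemize}
\item[(F1)] The singular values of a $p\times n$ standard Gaussian matrix, $p\le n$, lie within $p^{1/2}+u$ of $n^{1/2}$ with probability at least $1-2e^{-u^2/2}$ \citep{DS01}.
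\item[(F2)] For $q\ge m$, any $q$ real polynomials of degree at most $d$ in $m$ variables realize at most $(8edq/m)^m$ sign vectors in $\{-,0,+\}^q$ \citep{Wa68,GJ95}.
\item[(F3)] Suppose the increments of a real process have sub-Gaussian norm at most $\sigma$ times a metric with covering numbers $\mathcal N(\delta)$ and diameter at most $D$. Then its oscillation is at most $C\sigma[\int_0^D\{\log\mathcal N(\delta)\}^{1/2}\mathrm d\delta+uD]$ with probability at least $1-2e^{-u^2}$ \citep[Theorem 8.1.6]{Ve18}.
\end{itemize}

Write $S=\Omega^{1/2}W\Omega^{1/2}$, where $W=XX^\T/n$ and $X$ is $p\times n$ standard Gaussian. By (F1), the event $\mathcal A=\{\|W-I\|\le7\tau\}$ has probability at least $1-2e^{-2p}$. On $\mathcal A$ the minimax principle gives $|\hat t_h-t_h|\le8$ for all $h$ and $\Sigma$.

For $x>0$ we have $|1-xe^{\mathrm i\vartheta}|\ge\max(1,x)|\sin\vartheta|$. Since $\tau\le10^{-3}$, it follows that
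\begin{equation}\label{eq:r}
|r(\zeta)|\le1/80,\qquad|r'(\zeta)|\le1/80\qquad(99\le\im\zeta\le101).
\end{equation}
For $\im\zeta=100$ let
\[
z=e^{\tau\zeta},\qquad M=\Omega^{-1/2}\Sigma\,\Omega^{-1/2},\qquad R=R(\Sigma,\zeta)=\tau(I-zM)^{-1}.
\]
The matrix $R$ is normal with eigenvalues $r(\zeta-t_h)$, and $\hat a(\zeta)=\tau\tr\{W(W-zM)^{-1}\}$. The population version of $\hat a$ is $a(\zeta)=\sum_hr(\zeta-t_h)$.

\begin{lemma}\label{lem:ent}
For $1\le N\le3p$, the Frobenius covering numbers of
\[
\mathcal M_N=\{R(\Sigma,\zeta):N(\Sigma)\le N,\ \im\zeta=100\}\cup\{0\}
\]
satisfy $\int_0^{p^{1/2}}\{\log\mathcal N(\delta)\}^{1/2}\mathrm d\delta\lesssim\{pN\log(eN)\}^{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:r}, $\|R-r(\zeta)I\|_F\le N^{1/2}$. Covering the scalar $r(\zeta)$ gives $\mathcal N(\delta)\le Cp/\delta^2$ for $2N^{1/2}\le\delta\le p^{1/2}$, and this range contributes $O(p^{1/2})$. It remains to show that
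\begin{equation}\label{eq:ent}
\log\mathcal N(\delta)\lesssim p\log(CN/\delta)\qquad(\delta\le2N^{1/2}).
\end{equation}

We may assume there is some $\Sigma_0$ with $N(\Sigma_0)\le N$. Write any other such matrix as $\Sigma=\Sigma_0\exp\{\tau\diag(\xi)\}$. For $u>0$, the inequalities
\[
e^{-\tau u}x^\T\Sigma x\le x^\T\Omega x\le e^{\tau u}x^\T\Sigma_0x
\]
hold on a subspace of codimension at most $\#\{h:t_h(\Sigma)<-u\}+\#\{h:t_h(\Sigma_0)>u\}$. This number therefore bounds $\#\{j:\xi_j>2u\}$. Exchange $\Sigma$ and $\Sigma_0$, add the two bounds, and integrate against $2u\,\mathrm du$ on $(0,1)$ to get $\sum_j\min(\xi_j^2/4,1)\le2N$. Hence $\mathcal I=\{j:|\xi_j|>2\}$ has at most $2N$ elements, and the remaining coordinates of $\xi$ lie in a Euclidean ball of radius $(8N)^{1/2}$.

With $\Gamma=\Omega^{-1/2}\Sigma^{1/2}$, we have $\mathrm dR=zR\Gamma\diag(\mathrm d\xi)\Gamma^\T R$. Also $|z|\,\|R\Gamma\|^2=\max_h|r'(\zeta-t_h)|\le1$, because $\Gamma\Gamma^\T=M$. So $\xi\mapsto R$ is $1$-Lipschitz. Choose $\mathcal I$, in at most $2^p$ ways, and replace the remaining coordinates by a point of a $\delta/2$-net, in at most $(CN^{1/2}/\delta)^p$ ways.

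For each such choice, $R$ depends on $m\le\min(2N,p)+1$ real variables, namely $|z|$ and $\Sigma_{jj}$ for $j\in\mathcal I$. By Cramer's rule, the real and imaginary parts of its entries are ratios of polynomials of degree at most $4p$, with positive denominator $|\det(I-zM)|^2$. Compare each of these $2p^2$ numbers with each point of a grid of mesh $\delta/(4p)$ covering $[-1,1]$. The outcomes are the signs of at most $Cp^3/\delta$ polynomials, and matrices with the same signs are within $\delta/2$ of each other. By (F2) there are at most $(Cp^4/\delta)^m$ sign vectors. Finally, $m\log p\lesssim p\log(eN)$ because $x/\log(ex)$ increases on $[1,\infty)$. Multiplying the three counts proves \eqref{eq:ent}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:unif}]
\emph{Fluctuation.} Let $\Xi$ be $(W-I)/\tau$ with its eigenvalues clipped to $[-7,7]$. It is a diagonal block of an even, $3p^{-1/2}$-Lipschitz function of the symmetric matrix with off-diagonal blocks $X$ and $X^\T$ and zero diagonal blocks. Lipschitz functions of symmetric matrices keep their constant in Frobenius norm, so $X\mapsto\Xi$ is $5p^{-1/2}$-Lipschitz. On $\mathcal A$,
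\[
\hat a(\zeta)=\Phi(R,\Xi):=\tr\{(I+\tau\Xi)(I+R\Xi)^{-1}R\}.
\]
Consider $\Phi$ on the convex set $\|R\|\le1/80$, $\|\Xi\|\le7$. Its mixed derivative in directions $\dot R$ and $\dot\Xi$ is a sum of a fixed number of traces. Each contains $\dot R$ once, $\dot\Xi$ once, and otherwise matrices of bounded operator norm. The mixed derivative is thus at most $C\|\dot R\|_F\|\dot\Xi\|_F$ in modulus. By Gaussian concentration, $Z(R)=\Phi(R,\Xi)-E\Phi(R,\Xi)$ has increments of sub-Gaussian norm at most $Cp^{-1/2}\|R-R'\|_F$. Also $Z(0)=0$.

Apply (F3) and Lemma~\ref{lem:ent} to the real and imaginary parts of $Z$, with $u=3N^{1/2}$, for each power of two $N\le3p$. Outside an event of probability $4\sum_Ne^{-9N}<0.001$, we get $\sup_{\mathcal M_N}|Z|\lesssim\{N\log(eN)\}^{1/2}$ for all these $N$. Both $\hat a$ and $\Phi$ are bounded by $Cp$ and they agree on $\mathcal A$, so $E|\hat a-\Phi|^2\lesssim p^2e^{-2p}\lesssim1$. Therefore $E|\hat a-E\hat a|^2\lesssim1$ and, with probability at least $0.99$, both $\mathcal A$ and
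\begin{equation}\label{eq:fluct}
|\hat a(\zeta)-E\hat a(\zeta)|\lesssim[N(\Sigma)\log\{eN(\Sigma)\}]^{1/2}\qquad(\Sigma\in\cD,\ \im\zeta=100)
\end{equation}
hold.

\emph{Mean.} Fix $\Sigma$ and $\zeta$. Let $G=(W-zM)^{-1}$, $A=\tr(WG)=\hat a/\tau$ and $b=1-E(A)/n$. The matrix $G$ is symmetric, and it is a bounded smooth function of $X$ because $zM$ has positive definite imaginary part. Gaussian integration by parts gives, for any fixed matrix $B$,
\begin{gather}
E\tr(WGB)=b\,E\tr(GB)-\eta(B),\label{eq:stein}\\
\eta(B)=n^{-1}E\{(A-EA)\tr(GB)+\tr(GWGB)\}.\nonumber
\end{gather}
Now $G=W^{-1/2}(I-zW^{-1/2}MW^{-1/2})^{-1}W^{-1/2}$, and the middle factor has norm at most $1/\tau$ by \eqref{eq:r}. Hence
\[
|\tr(GB)|\le\tau^{-1}\|B\|\tr(W^{-1}),\qquad|\tr(GWGB)|\le\tau^{-2}\|B\|\tr(W^{-1}).
\]
Each diagonal entry of $W^{-1}$ is distributed as $n/\chi^2_{n-p+1}$, so $E\{\tr(W^{-1})\}^2\lesssim p^2$. Since $E|A-EA|^2\lesssim\tau^{-2}$, we obtain $|\eta(B)|\lesssim\|B\|p/(n\tau^2)=\|B\|$.

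Put $w_0=\zeta-\tau^{-1}\log b$ and $B=(bI-zM)^{-1}$. By \eqref{eq:r}, $w_0$ and $w(\zeta)$ are within $1/40$ of $\zeta$, and $\|B\|\le1/\tau$. Also $\tau b\tr B=a(w_0)$. Substituting $WG=I+zMG$ in \eqref{eq:stein} gives $E\tr G=\tr B+\eta(B)$. Using \eqref{eq:stein} with the identity matrix gives $EA=bE\tr G-\eta(I)$. Together these yield $|E\hat a(\zeta)-a(w_0)|\lesssim1$. Moreover $|w(\zeta)-w_0|\le2|\hat a-E\hat a|/p$ and $|a'|\le p/80$. So \eqref{eq:fluct} implies
\begin{equation}\label{eq:mp}
|\hat a(\zeta)-a\{w(\zeta)\}|\lesssim[N(\Sigma)\log\{eN(\Sigma)\}]^{1/2}.
\end{equation}

\emph{Inversion.} We may take $\varphi_\infty=0$. The only pole of $r$ in the strip is at zero, with residue $-1$. The residue theorem and conjugate symmetry give $\sum_h\varphi(t_h)=\pi^{-1}\im\int\varphi(w)a(w)\,\mathrm dw$, along $\R+100\mathrm i$ or equally along its image under $w(\cdot)$. Compare the latter integral with $\hat F(\varphi)$, using \eqref{eq:mp} and $|w'|\le2$.
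\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fun}]
Since $(Lt+\ell)^2-v^2=\ell^2$, one choice of the root $v$ is within $\ell$ of $Lt+\ell$. Hence, for complex $t$,
\begin{equation}\label{eq:v}
|\im v(t)|\le L|\im t|+\ell,\qquad 1+|v(t)|\gtrsim1+|t| .
\end{equation}
For real $t$, $v(t)$ is real or purely imaginary, and $|v(t)|\le v(|t|)$. For $t>0$ the ratio $v(t)^2/t$ is increasing and at least $2/s_0$, and it is at most $3/s_0$ when $t\le s_0$. We also have $|\kappa(x)|+|\kappa'(x)|\lesssim e^{6|\im x|}(1+|x|)^{-6}$. An even entire function that is real on $\R$ is real on the imaginary axis, so $f$ and $\chi_s$ are nonnegative on $\R$.

i. Write $f=f_1+f_2$ for the two terms. For real $v$, $1-(\sin v/v)^2\asymp\min(v^2,1)$. Hence $f_1(t)\asymp\min(t^2,s_0^2)$ for $t\ge0$. In that range $f_2(t)\lesssim t^2(Lt+\ell)^{-5}\le\min(t^2,s_0^2)$. On all of $\R$ we have $f_2\le\min(t^2,1)$ and $f_1\lesssim e^{4\ell}s_0^2\min(|v|^4,1)\lesssim e^{4\ell}\min(t^2,1)$.

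If $-\ell/L\le t\le0$, then $v=\mathrm iy$ with $y^2\ge|t|/s_0$. Since $(\sinh y/y)^2-1\ge y^2/3$, this gives $f_1\ge t^2/9$. If $-24\le t\le-\ell/L$, the last bracket in $f_2$ is at least $1/2$, so $f_2\gtrsim t^2$.

ii. We have $1\le(s/s_0)^{1/2}\le V\le2L$. On $\R$, $0\le u_s\le1$, which gives the first claim. If $t\ge s$, then $v(t)\ge V$ and $u_s(0)-u_s\{v(t)\}\ge1-CV^{-5}$. The second claim follows from $x^4\ge1-4(1-x)$.

For $|\im x|\le\ell$ we have $|u_s(x)|\lesssim e^{6\ell}$. If also $|x|\le V/4$, then $|u_s''(x)|\lesssim e^{6\ell}V^{-2}$. Since $u_s'(0)=0$, it follows that $|u_s(0)-u_s(x)|\lesssim e^{6\ell}\min(|x|^2/V^2,1)$. The third claim follows because $|v(t)|^2/V^2\le|t|/s$ for $|t|\le s$.

iii. Take $f_\infty=s_0^2$ and $(\chi_s)_\infty=u_s(0)^4$. By \eqref{eq:v} and $V\le2L$, in the strip $|\im t|\le101$ both $|\sin v/v|^2$ and $|u_s(v)|$ are at most $e^{CL}(1+|t|)^{-2}$. There also $|\int_0^{Lt+\ell}\kappa|\le e^{CL}$, and the rational factor in $f_2$ is $O\{(1+|t|)^{-2}\}$.
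\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sand}]
Work on the event of Proposition~\ref{pr:unif}, and fix $\Sigma$, $k$ and $\ell$. Write \eqref{eq:T} as $T_0+\tau^2\hat P$, and let $P$ be $\hat P$ with each $\hat F(\varphi)$ replaced by $\sum_h\varphi(t_h)$. Put $D=D_k(\Sigma)$ and $\rho^2=\sum_{h\in J}\min(t_h^2,1)$. Then $\tau^2\rho^2\lesssim D$, and $\alpha_{k,\ell}=\tau^2ks_0^2$.

If $|\hat t_h|>16$, then $t_h/\hat t_h\in[1/2,3/2]$ and $\tau|t_h-\hat t_h|\le1$, so $g(\tau\hat t_h)\asymp g(\tau t_h)$. Moreover $\hat J\subset J$, and $\hat J$ contains every $h\in J$ with $|t_h|>24$. Thus
\begin{equation}\label{eq:T0}
T_0\lesssim D\lesssim T_0+\tau^2\sum_{h\in J,\,|t_h|\le24}t_h^2 .
\end{equation}

There are at most $k$ indices outside $J$, and they all have $t_h\ge0$. So $\{\sum_h\chi_s(t_h)-k\}_+\le\sum_{h\in J}\chi_s(t_h)$. Lemma~\ref{lem:fun} and $\int_0^1\min(t^4/s^4,1)s\,\mathrm ds\le\min(t^2,1)$ then give
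\begin{equation}\label{eq:Pup}
P\lesssim ks_0^2+e^{24\ell}\rho^2 .
\end{equation}

For the reverse inequality, let $\delta_s=C(s_0/s)^{5/2}$ be as in Lemma~\ref{lem:fun}. Choose $s_1\ge s_0$, with $s_1\asymp s_0$, such that $\delta_s\le1/2$ for $s\ge s_1$. For $s_1\le s\le1$,
\[
\Big\{\sum_h\chi_s(t_h)-k\Big\}_+\ge\tfrac12\,\#\{h>k:t_h\ge s\}-k\delta_s .
\]
For $t\ge0$ we have $\min(t^2,1)\le Cf(t)+2\int_{s_1}^1 1(t\ge s)\,s\,\mathrm ds$, the integral being zero if $s_1>1$. Also $\int_{s_0}^\infty\delta_ss\,\mathrm ds\lesssim s_0^2$. The indices with $-24\le t_h<0$ are covered by the lower bound on $f$. Hence
\begin{equation}\label{eq:Plow}
\sum_{h\in J,\,|t_h|\le24}t_h^2\lesssim P+ks_0^2 .
\end{equation}
Inequalities \eqref{eq:T0}--\eqref{eq:Plow} prove the theorem for $T_0+\tau^2P$.

Finally, $N(\Sigma)\le1+k+\rho^2$ and $e^{C_0L}\lesssim k^{1/8}$. Proposition~\ref{pr:unif} gives
\[
|\hat P-P|\lesssim k^{1/8}(k+\rho^2)^{5/8}\le k^{3/4}+\rho^{3/2}.
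\]
Here $k^{3/4}\lesssim k/L^4\le ks_0^2$, and $\rho^{3/2}\le\theta\rho^2+\theta^{-3}$ for every $\theta>0$. Taking $\theta$ to be a small universal constant completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, part i]
Let $\gamma_0=\min\{e^{-24},c_1/(4C_1)\}$ and $\ell=\min\{L_k,\log(1/\gamma)/24\}$. Then $1\le\ell\asymp\log\min(ek,1/\gamma)$, and $C_1e^{24\ell}\gamma^2\le C_1\gamma\le c_1/4$. If $n\ge Cn_*$ with $C$ large, then $n\ge10^6p$ and $C_1\alpha_{k,\ell}\le c_1\varepsilon^2/4$. By Theorem~\ref{th:sand}, with probability at least $0.99$, $T_{k,\ell}\le c_1\varepsilon^2/2$ under the null hypothesis. Under the alternative $\Delta_k\ge\Delta_H\ge\varepsilon$, so $T_{k,\ell}\ge3c_1\varepsilon^2/4$ with the same probability.
\end{proof}

\subsection*{Lemmas and proofs for the lower bound}

In this part $L$, $s$ and $t_h$ are defined afresh. We use Bernstein's lemma: a polynomial of degree at most $L$ that is bounded by $M$ on $[-1,1]$ is bounded at any complex $z$ by $M(|z|+|z^2-1|^{1/2})^L\le Me^{L|z|}$.

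\begin{lemma}\label{lem:mom}
Let $1\le d\le L$ be integers, $s=10^{-3}/(Ld)$ and $0<\beta\le1/2$. On $\mathcal E=[-1,-s]\cup[s,1]$ put $\omega(t)=1$ for $t>0$ and $\omega(t)=e^dt^2/s^2$ for $t<0$. There are probability measures $\nu_0$ and $\nu_1$ on $[-1,1]$ with the same first $L$ moments, such that $\nu_0$ is supported on $\mathcal E\cup\{0\}$, $\int_{\mathcal E}\omega\,\mathrm d\nu_0\le\beta$, and $\nu_1(t^2\ge c\beta s^2)=1$.
\end{lemma}

\begin{proof}
Let $P$ be a real polynomial of degree at most $L$, with $P(0)=0$ and $|P|\le\omega$ on $\mathcal E$. We first show that $|P(z)|\le C$ for complex $|z|\le s$. Define a polynomial $Q$ by
\[
P(t)=P(s)\,t/s+t(t-s)Q(t)/s^2 .
\]
Then $|Q|\le2$ on $[2s,1]$ and $|Q|\le e^d$ on $[-1,-s]$. Let $M=\max_{[-1,1]}|Q|$. By Bernstein's lemma and Cauchy's estimate, the $j$th coefficient of $Q$ is at most $M(eL/j)^j$ in modulus. On $[-s,2s]$ this gives $|Q(t)-Q(2s)|\le2M\sum_{j\ge1}(2eLs)^j\le M/2$. Hence $M\le\max(e^d,4)\le2e^d$.

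Let $x_0=d/(e^3L)$, and let $Q_d$ be the Taylor polynomial of $Q$ at zero of degree $d$. For $|z|\le x_0$ we have $|Q-Q_d|\le M\sum_{j>d}e^{-2j}\le1$. So $|Q_d|\le3$ on $[2s,x_0]$. The increasing affine map from this interval to $[-1,1]$ takes the disc $|z|\le s$ to within $6s/(x_0-2s)\le d^{-2}$ of $-1$. On that disc, Bernstein's lemma now gives $|Q_d|\le3(1+3/d)^d\le3e^3$. Thus $Q$ and $P$ are bounded there by a universal constant.

The even part of $P$ vanishes to second order at zero. By the Schwarz lemma, $|P(t)+P(-t)|/2\le C_2t^2/s^2$ for $|t|\le s$, where we take $C_2\ge1$. Let $t_*=s(\beta/C_2)^{1/2}$, and let $\lambda$ be uniform on $\{-t_*,t_*\}$. On the polynomials of degree at most $L$ that vanish at zero, normed by $\sup_{\mathcal E}|P|/\omega$, the functional $P\mapsto\int P\,\mathrm d\lambda$ has norm at most $\beta$. By the Hahn--Banach and Riesz theorems, it is represented by a signed measure $\mu=\mu^+-\mu^-$ on $\mathcal E$ with $\int\omega\,\mathrm d|\mu|\le\beta$. Since $\omega\ge1$, also $|\mu|(\mathcal E)\le\beta$. Set $\nu_1=(\lambda+\mu^-)/\{1+\mu^-(\mathcal E)\}$. Let $\nu_0$ equal $\mu^+/\{1+\mu^-(\mathcal E)\}$ on $\mathcal E$, with its remaining mass at zero.
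\end{proof}

Let $\Omega_{12}$ denote the block of $\Omega$ formed by the first $\lfloor p/2\rfloor$ rows and the last $\lceil p/2\rceil$ columns.

\begin{lemma}\label{lem:sep}
If $\|\Omega\|\le2$ and $\Omega_{12}$ has at least $p/3$ singular values no smaller than $\sigma$, then $\Delta_{\lfloor p/4\rfloor}(\Omega)^2\gtrsim p\sigma^2$.
\end{lemma}

\begin{proof}
For $\Omega'\in\cF_{\lfloor p/4\rfloor}$, the block $\Omega'_{12}$ has rank at most $p/4$. By Weyl's inequality, $\Omega_{12}-\Omega_{12}'$, and hence $\Omega-\Omega'$, has at least $p/12$ singular values no smaller than $\sigma$. So at least $p/12$ eigenvalues $x$ of $\Omega^{-1}\Omega'$ satisfy $|x-1|\ge\sigma/2$. As $\sigma\le2$, each contributes $1/x+\log x-1\gtrsim\sigma^2$ to $K(\Omega,\Omega')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, part ii]
It suffices to take $H=\lfloor p/4\rfloor$. Suppose two priors each give probability at least $0.99$ to the corresponding hypothesis. Then $\mathcal R_n$ is at least $0.98$ minus the total variation distance between the two marginal laws of the data.

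Let $\mathcal L_\theta$ be the likelihood ratio of $n$ observations from $N_q(0,I+\theta uu^\T)$ against $N_q(0,I)$, averaged over a uniform unit vector $u$. For $\theta,\theta'\in(-1,1/4]$, Gaussian integration under $N_q(0,I)$ gives
\begin{equation}\label{eq:chi}
E(\mathcal L_\theta\mathcal L_{\theta'})=E\{1-\theta\theta'(u^\T u')^2\}^{-n/2}=\sum_{j\ge0}b_j(\theta\theta')^j,\qquad
b_j=\frac{(n/2)_j(1/2)_j}{j!\,(q/2)_j}\le\frac{(n/2)_j}{(q/2)_j},
\end{equation}
where $u'$ is an independent copy of $u$ and $(x)_j$ is the rising factorial.

\emph{The first term of $n_*$.} Let $1\le n\le p/20$. Compare $\Omega=I$ with $\Omega_\delta=I-(1-\delta)uu^\T$, where $u$ is uniform and $0<\delta<1$. By \eqref{eq:chi}, the chi-squared divergence is at most
\[
\sum_{j\ge1}\frac{(n/2)_j}{(p/2)_j}=\frac n{p-n-2}\le\frac1{17},
\]
so the total variation distance is at most $1/8$.

We claim that $\Delta_H(\Omega_\delta)\to\infty$ as $\delta\to0$ whenever $u$ has no zero entry. Otherwise, along a sequence, there are $\Omega'_\delta\in\cF_H$ such that the eigenvalues of $\Omega_\delta^{-1}\Omega'_\delta$ stay bounded away from zero and infinity. Their loadings and error variances are then bounded. A subsequence converges to a matrix $\Lambda\Lambda^\T+\Sigma$ whose kernel is exactly the span of $u$. Then $u^\T\Sigma u=0$, so $\Sigma=0$, and the limit has rank at most $H<p-1$. This is a contradiction. Choosing $\delta$ small therefore gives $\mathcal R_n\ge0.8$.

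\emph{The second term of $n_*$.} Let $n\ge p$ and $\tau=(p/n)^{1/2}$. Put $m=\lceil p/3\rceil$, $\beta=k/(100m)$ and $L=2\lceil\log(ek)\rceil$, and take an integer $1\le d\le L$ to be chosen. Define two priors by
\[
\Omega=I+\frac\tau4\sum_{h=1}^mt_hu_hu_h^\T ,
\]
where $U=(u_1,\ldots,u_m)$ is a uniformly distributed orthonormal frame. The $t_h$ are drawn independently of $U$ and of each other, all from $\nu_0$ or all from $\nu_1$ of Lemma~\ref{lem:mom}.

Under $\nu_0$, Markov's inequality gives $\sum_{h:t_h\ne0}\omega(t_h)\le k$ with probability at least $0.99$. On that event at most $k$ weights are positive, and the squares of the negative weights sum to at most $e^{-d}s^2k$. No weight is negative if $e^d>k$. By \eqref{eq:D} with $\Sigma=I$,
\begin{equation}\label{eq:null}
\Delta_k(\Omega)^2\le e^{-d}\tau^2s^2k,\qquad\text{and}\qquad\Omega\in\cF_k\ \text{ if }e^d>k .
\end{equation}

Under $\nu_1$, write $\Omega_{12}=(\tau/4)U_1\diag(t)U_2^\T$, where $U_1$ and $U_2$ are the two row blocks of $U$. Each has at least $m$ rows. Their least singular values exceed a universal constant with probability at least $0.99$. For large $p$ this follows from (F1), on writing $U=Y(Y^\T Y)^{-1/2}$ with $Y$ standard Gaussian. For the finitely many other $p$ it follows from almost sure positivity. Lemma~\ref{lem:sep} then gives
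\begin{equation}\label{eq:alt}
\Delta_H(\Omega)^2\ge c_2\tau^2s^2k ,
\end{equation}
where $c_2\le1$ does not depend on $d$.

To compare the marginal laws, change the law of the weights from $\nu_0$ to $\nu_1$ one index at a time. At step $h$, condition on all $(t_j,u_j)$ with $j\ne h$. The projections of the data on the span of these $u_j$ have a law that does not change. They are independent of the projections on the orthogonal complement, which has dimension $q=p-m+1\ge2p/3$ and in which $u_h$ is uniform.

Let $\mu_j=\int t^j\,\mathrm d(\nu_0-\nu_1)$. Then $\mu_j=0$ for $j\le L$, and $|\mu_j|\le2\int t^2\,\mathrm d\nu_0\le2\beta$ for $j>L$ because the second moments agree. Since $n\ge q$, we have $b_j\le(n/q)^j\le\{3/(2\tau^2)\}^j$. Hence \eqref{eq:chi} gives
\[
E\Big\{\int\mathcal L_{\tau t/4}\,\mathrm d(\nu_0-\nu_1)(t)\Big\}^2=\sum_{j>L}b_j(\tau/4)^{2j}\mu_j^2\le4\beta^2\,9^{-L}.
\]
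By convexity, each step changes the marginal law by at most $\beta3^{-L}$ in total variation. The total change is at most $m\beta3^{-L}\le0.01$.

Now choose $d=\lceil\min[\log(ek),\log\{2/(c_2\gamma^2)\}]\rceil$ and $n_0=c_2ps^2k/\varepsilon^2$. Then $d\asymp\log\min(ek,1/\gamma)$, so $p+n_0\asymp n_*$. If $n_0<p$, the first part of the proof applies to every $n\le cn_*$. Otherwise take $n=\lfloor n_0\rfloor$, which is at least $\max(p,n_0/2)$. Then \eqref{eq:alt} gives $\Delta_H\ge\varepsilon$. Either $e^d>k$ or $e^{-d}\le c_2\gamma^2/2$, and in both cases \eqref{eq:null} gives $\Delta_k\le\gamma\varepsilon$. Thus $\mathcal R_n\ge0.97$. The result follows because $\mathcal R_n$ is nonincreasing in $n$.
\end{proof}

\subsection*{Remaining proofs}

\begin{proof}[Proof of Corollaries~\ref{co:post} and~\ref{co:sel}]
When $\gamma=0$, \eqref{eq:null} shows that Theorem~\ref{th:main}, part ii, holds with null hypothesis $\Omega\in\cF_k$. For Corollary~\ref{co:post}, apply it to the test that accepts on $\mathcal B$. For part ii of Corollary~\ref{co:sel}, apply it to the test that accepts when $\tilde k\le k$, with $\varepsilon^2=cpk/\{n\log^4(ek)\}$.

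For part i, work on the event of Theorem~\ref{th:sand}. If $\Omega\in\cF_k$, then $T_{k,L_k}\le C_1\alpha_{k,L_k}$, so $\hat k\le k$. This always applies to $k=p$. The lower bound in the same theorem then gives $c_1\Delta_{\hat k}(\Omega)^2\le2C_1\alpha_{\hat k,L_{\hat k}}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lrt}]
The set $\cF_k$ is semialgebraic, of dimension at most $p(k+1)$. It therefore has a point near which it is a smooth manifold of codimension at least $\nu=p(p+1)/2-p(k+1)$. At such a point the likelihood ratio statistic is asymptotically chi-squared, with degrees of freedom equal to the codimension \citep{Dr09}. The level constraint forces $\liminf q_n\ge\nu$.

Let $\Omega_n=I+n^{-1/2}\Theta$. Here $\Theta$ is symmetric with zero diagonal blocks, and $\Theta_{12}$ is $k^{1/2}$ times an identity matrix, padded with a zero column if $p$ is odd. For $n>k$, Lemma~\ref{lem:sep} gives $\Delta_{\lfloor p/4\rfloor}(\Omega_n)^2\gtrsim pk/n$.

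Under $\Omega_n$, $n^{1/2}(S-I)$ converges in law to $Z=\Theta+Y$. The matrix $Y$ is symmetric with independent centred Gaussian entries, of variance one above the diagonal and two on it. Apply \eqref{eq:D} to $S$ with $\Sigma=I$. This bounds $n\Delta_k(S)^2$ by a variable that converges in law to
\[
Q=\tfrac12\|Z\|_F^2-\tfrac12\sum_{h\le k}\lambda_h(Z)_+^2 ,
\]
where $\lambda_h$ is the $h$th largest eigenvalue. The first term has mean at most $p(p+1)/2+pk/2$ and variance at most $3p^2$. For $C\le k\le cp$, the semicircle law and $\|\Theta\|=k^{1/2}$ give $\lambda_k(Z)\ge1.9p^{1/2}$ with probability at least $0.99$. So, with probability at least $0.9$,
\[
Q\le p(p+1)/2-1.3pk+10p<\nu-1 .\qedhere
\]
\end{proof}

\end{document}
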